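\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=\textnormal{(\alph*)}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ontheproofs}[thm]{On the proofs}
\newtheorem{thing}[thm]{}
\newtheorem*{results}{Summary of main results}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{thm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\CHM}{\mathbf{CHM}}
\newcommand{\ceq}{\coloneqq}
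\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\holim}{holim}

\title[On the Picard group of $p$-complete motivic spectra]{On the Picard group of $p$-complete motivic spectra over the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, the Picard groups of $p$-complete motivic spectra and of mod-$p$ Voevodsky motives over $\C$ have infinite rank. We attach an invertible spectrum to each $p$-adic idempotent endomorphism of an Abelian variety, and we determine exactly which Hodge types occur for invertible Chow motives mod $p$. Some of these spectra have the bigraded homotopy groups of a sphere without being spheres.
\end{abstract}

\maketitle
\tableofcontents

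\section*{Introduction}

\noindent
In the classical stable homotopy category, every invertible object is a sphere, and this remains true after completing at a prime.
The motivic stable homotopy category of a field has a two-parameter family of spheres $S^{a,b}$, and over many fields it has other invertible objects as well.
Hu constructed examples from quadratic extensions and Pfister forms (\cite{hu}).
Bachmann proved that the reduced motive of a smooth affine quadric is invertible (\cite{bachmann-quadrics}), and Vishik described the subgroup that these motives generate in the Picard group of mod-$2$ motives (\cite{vishik}).

All of these objects are twisted forms of spheres, so they give nothing new over an algebraically closed field.
For the $p$-complete category over $\C$, where most computations of motivic stable stems take place, this leaves the following questions.
\begin{enumerate}
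\item\label{q:a} Is every invertible object a sphere?
\item\label{q:b} Which Hodge types can an invertible object have?
\item\label{q:c} Can the spheres be recognized, among invertible objects, by their homotopy groups?
\end{enumerate}

\begin{results}
Precise statements are in \S\ref{sec:results}.
For every prime $p$, we
\begin{enumerate}
\item show that the Picard group has infinite rank, both for $p$-complete motivic spectra and for motives with $\F_p$-coefficients.
\item show that the Hodge types of pure invertible objects are exactly the characters of the Serre group which are invariant under a decomposition group at $p$.
\item find invertible objects, of infinite order modulo spheres, which receive a map from $S^{1,0}$ inducing a bijection on every bigraded homotopy group.
\end{enumerate}
Question \ref{q:a} also makes sense for the uncompleted category, and we do not answer it there.
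\end{results}

\noindent
Let us indicate the closest earlier work.
With coefficients in a sufficiently large number field, the motive of a CM Abelian variety is classically a sum of invertible motives, whose Hodge types are characters of the Serre group (see \cite{schappacher}).
The projectors and the relations that prove invertibility have denominators which grow with the dimension, so for a fixed prime $p$ they cannot in general be reduced mod $p$.
Our construction involves no denominators and works for spectra.
For a CM elliptic curve, the splitting of the motive at a split prime is elementary and may be known to experts, but we are not aware of an earlier answer to \ref{q:a}.

We cut Abelian varieties into pieces using endomorphisms which are idempotent modulo a power of $p$.
Endomorphisms of this kind are used in \cite[Theorem 1.2(b)]{hn} to decompose the torsion motives of certain Enriques surfaces.
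The invertible object attached to each piece is a motivic counterpart of the dualizing sphere of a $p$-compact group (\cite{bauer}, following \cite{klein}).

\begin{notation}
The base field is $\C$, and $p$ is any prime.
\begin{itemize}
\item
$\SH$ is the motivic stable homotopy category, and $\SH_p$ is its localization at the mod-$p$ equivalences, with the completed smash product.
We use the same symbol for an object of $\SH$ and for its image in $\SH_p$.
A \emph{sphere} is an object of the form $S^{a,b}$.
\item
$\DM$ is Voevodsky's big triangulated category of motives with $\F_p$-coefficients, and $M\colon\SH\to\DM$ is the usual symmetric monoidal functor, so that $M(S^{a,b})=\one(b)[a]$.
It preserves homotopy colimits and factors through $\SH_p$.
We write $M(Y)$ for $M(\Sigma^\infty_+Y)$.
\item
$\CHM$ is the category of covariant Chow motives with $\F_p$-coefficients, viewed as a full subcategory of $\DM$.
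Singular homology with $\F_p$-coefficients is a symmetric monoidal functor $H_*$ on $\CHM$.
\item
$\Pic(\mathcal C)$ is the group of isomorphism classes of invertible objects of $\mathcal C$.
\end{itemize}
\end{notation}

\section{Statements of main results}
\label{sec:results}

\begin{thing}
\label{thing:serre}
Let $\Qbar\subset\C$ be the field of algebraic numbers, let $G\ceq\Gal(\Qbar/\Q)$, and let $c\in G$ be complex conjugation.
Fix an embedding $\Qbar\to\Qbar_p$, with decomposition group $D\subset G$, and put $R\ceq\Qbar\cap\Z_p$.
This is a Henselian discrete valuation ring with uniformizer $p$, residue field $\F_p$, and fraction field $\Qbar^D$.

Let $X_p$ be the group of locally constant functions $\chi\colon G/D\to\Z$ such that
\begin{equation}
\label{eq:serre}
\chi(\rho\sigma)+\chi(\rho c\sigma)\quad\text{is independent of $\rho,\sigma\in G$.}
\end{equation}
These are the $D$-invariant characters of the Serre group, although we will only use the definition just given.
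\end{thing}

\begin{thing}
Call an invertible object $L$ of $\SH_p$ \emph{pure} if $M(L)$ is a Chow motive.
The pure objects form a subgroup $\Pic^{\mathrm{pure}}(\SH_p)$ of $\Pic(\SH_p)$, which maps to $\Pic(\CHM)$.
The sphere $S^{a,b}$ is pure if and only if $a=2b$, because $\Hom(N,N'[i])=0$ for Chow motives $N,N'$ and $i>0$.
\end{thing}

\begin{thm}
\label{thm:spheres}
Let $A$ be an Abelian variety, let $e\in\End(A)\otimes R$ be an idempotent, and let $h$ be the rank of $eH_1(A,R)$.
Then $\Sigma^\infty_+A$ has an invertible direct summand $S_e$ in $\SH_p$ such that
\[
H_*(M(S_e))=\textstyle\bigwedge^h eH_1(A,\F_p)\subseteq H_h(A,\F_p).
\]
\end{thm}

\noindent
In particular, $S_e$ is pure.
Our second theorem describes the invariant which tells these objects apart.

\begin{thm}
\label{thm:types}
There is a homomorphism $\Pic(\CHM)\to X_p$, $N\mapsto\chi_N$, the \emph{Hodge type}, with the following properties.
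\begin{enumerate}
\item\label{item:tate}
The Hodge type of $\one(b)[2b]$ is the constant function $b$.
\item\label{item:formula}
The Hodge type of $M(S_e)$ sends $\sigma\in G$ to the rank of $\sigma(e)\in\End(A)\otimes\Qbar$ acting on $\Lie(A)$.
\item\label{item:onto}
The composition $\Pic^{\mathrm{pure}}(\SH_p)\to\Pic(\CHM)\to X_p$ is surjective.
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor:rank}
The groups $\Pic(\SH_p)$ and $\Pic(\DM)$ have infinite rank.
More precisely, for each imaginary quadratic field $K$ in which $p$ splits, choose an elliptic curve with endomorphism ring $\cO_K$ and an idempotent $e\neq0,1$ in $\cO_K\otimes R$, and put $S_K\ceq S_e$.
Then the $S_K$ are linearly independent modulo spheres, and the $M(S_K)$ are linearly independent modulo the objects $\one(b)[a]$.
\end{cor}

\begin{thm}
\label{thm:homotopy}
For each such $K$, there is a map $S^{1,0}\to S_K$ in $\SH_p$ which induces an isomorphism on $\pi_{a,b}$ for all $a,b\in\Z$.
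\end{thm}

\begin{ontheproofs}
In \S\ref{sec:mult}, we show that the action of $\End(A)$ on the mod-$p$ motive of $A$ factors through a finite quotient ring.
The point is that the origin of a Jacobian is, modulo $p$, a Chern class, so the question can be moved to $K$-theory.
It follows that an idempotent $e$ splits $\Sigma^\infty_+A$ into a smash product of two Hopf algebras in $\SH_p$, even when $A$ is simple.
These Hopf algebras are dualizable, and $S_e$ is the object of integrals of one of them (\S\ref{sec:spheres}).

In \S\ref{sec:types}, we lift the projector of an invertible mod-$p$ motive to a homological projector with coefficients in $R$.
Its image is a line, and the Hodge type records the bidegrees of the Galois conjugates of this line.
Theorem \ref{thm:homotopy} is proved in \S\ref{sec:homotopy} by comparing Adams towers.
\end{ontheproofs}

\begin{rmk}
We do not determine the kernel of the Hodge type.
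Proving it trivial would be at least as hard as the Hodge conjecture for Weil classes.
Indeed, let $A$ be of Weil type for an imaginary quadratic field $K$, with $\cO_K\subseteq\End(A)$, let $p$ split in $K$, and let $e\neq0,1$ be an idempotent of $\cO_K\otimes R$.
Then $M(S_e)$ has constant Hodge type by \ref{thm:types}\ref{item:formula}, and an isomorphism from a Tate motive to $M(S_e)$ would give an algebraic cycle with nonzero component in the space of Weil classes.
\end{rmk}

\section{Multiplication by \texorpdfstring{$n$}{n} on the motive of an Abelian variety}
\label{sec:mult}

\noindent
The goal of this section is Corollary \ref{cor:congruent}.
We write $[n]$ for multiplication by $n$.

\begin{prop}
\label{prop:mult}
For every Abelian variety $A$, there is an integer $n\geq1$ such that $M([n])=M([0])$ in $\End(M(A))$.
\end{prop}

\begin{proof}
First let $A=J$ be the Jacobian of a smooth projective curve $C$ of genus $g\geq1$.
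Fix $x_0\in C$, let $\mathcal P$ be the Poincar\'e bundle on $C\times J$ which is trivial on $\{x_0\}\times J$, and put
\[
\xi\ceq-[R\mathrm{pr}_{J*}\,\mathcal P(-x_0)]\in K_0(J).
\]
By Grothendieck--Riemann--Roch, the Chern character of $\xi$ in cohomology is $g+\theta$, where $\theta$ is the principal polarization, so its total Chern class is $\exp(\theta)$.
(This is Mattuck's formula for the Picard bundle; see \cite[Ch.\ VII, \S4 and Ch.\ VIII, \S2]{acgh}.)
Thus $c_g(\xi)$ is a zero-cycle of degree $\theta^g/g!=1$.
The group of zero-cycles of degree $0$ modulo rational equivalence is divisible, being generated by images of Jacobians of curves.
Hence $c_g(\xi)$ is the class of the origin in $\CH^g(J)/p$.

For $m\in\Z$, define the smooth morphism $d_m\colon J\times J\to J$ by $d_m(x,y)\ceq y-mx$.
Its fiber over the origin is the graph of $[m]$, so
\[
M([m])=c_g(d_m^*\xi)\quad\text{in }\CH^g(J\times J)/p.
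\]
On $C\times J\times J$ we have $(\mathrm{id}_C\times d_m)^*\mathcal P\cong\mathcal P_2\otimes\mathcal P_1^{-m}$, where $\mathcal P_i$ is the pullback of $\mathcal P$ along the $i$th copy of $J$.
Choose $t$ with $p^t>2g$.
In $K_0(C\times J\times J)$, we have $[\mathcal P_1^{-1}]=1+u$ with $u$ nilpotent.
For fixed $i\geq1$, the $p$-adic valuation of $\binom{p^r}{i}$ tends to infinity with $r$.
So for $r$ large, $(1+u)^{p^r}\equiv1$ modulo $p^t$.
By flat base change, it follows that
\[
d_{p^r}^*\xi=d_0^*\xi+p^t\zeta
\]
for some $\zeta\in K_0(J\times J)$.
The total Chern class of $p^t\zeta$ is $c(\zeta)^{p^t}$, which equals $1$ in $\CH^*(J\times J)/p$ because $p^t>\dim(J\times J)$.
Therefore $M([p^r])=M([0])$.

In general, we may assume $A\neq0$.
Then $A$ is a quotient of a Jacobian $J$, and by Poincar\'e reducibility there are homomorphisms $i\colon A\to J$ and $q\colon J\to A$ with $qi=[m]$ for some $m\geq1$.
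With $r$ as above, $M([mp^r])=M(q)M([p^r])M(i)=M([0])$.
\end{proof}

\begin{cor}
\label{cor:congruent}
Let $A$ and $n$ be as in Proposition \ref{prop:mult}.
If $f,f'\in\Hom(A^i,A^j)$ are congruent modulo $n$, then $M(f)=M(f')$.
\end{cor}

\begin{proof}
Taking tensor powers gives $M([n])=M([0])$ on $M(A^j)$.
If $f'=f+nw$, then $f'$ is the composition
\[
A^i\xrightarrow{(f,w)}A^j\times A^j\xrightarrow{\mathrm{id}\times[n]}A^j\times A^j\xrightarrow{+}A^j.
\]
Replacing $[n]$ by $[0]$ turns this composition into $f$ and does not change the induced map of motives.
\end{proof}

\section{The invertible spectrum attached to an idempotent}
\label{sec:spheres}

\noindent
We begin by recalling two known results.

\begin{thing}
\label{thing:conservative}
By \cite[Theorem 16]{bachmann-cons}, over a field of characteristic $0$ and finite $2$-cohomological dimension, a motivic spectrum vanishes if it is effective, is connective for the homotopy $t$-structure, and has vanishing motive with $\Z$-coefficients.

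Let $f$ be a map between suspension spectra of motivic spaces over $\C$.
The spectrum $\mathrm{Cone}(f)/p$ is effective and connective, and its motive with $\Z$-coefficients vanishes if $M(f)$ is an isomorphism.
So if $M(f)$ is an isomorphism, then $f$ is an isomorphism in $\SH_p$.
\end{thing}

\begin{thing}
\label{thing:integrals}
Let $\mathcal C$ be a rigid symmetric monoidal category in which idempotents split.
Let $T$ be a Hopf algebra in $\mathcal C$ with multiplication $m$, counit $\varepsilon$, and invertible antipode.
Then there are an invertible object $I$ and a split monomorphism $\iota\colon I\to T$ such that
\begin{equation}
\label{eq:integral}
m\circ(\mathrm{id}_T\otimes\iota)=\varepsilon\otimes\iota\colon T\otimes I\to T.
\end{equation}
See \cite[\S3]{bklt}; one calls $I$ the \emph{object of integrals} of $T$.
For vector spaces, this is the theorem of Larson and Sweedler that the integrals in a finite-dimensional Hopf algebra form a line.
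\end{thing}

\begin{thing}
\label{thing:setup}
Let $A$ and $e$ be as in Theorem \ref{thm:spheres}.
Choose $n$ as in Proposition \ref{prop:mult}.
After replacing it by a multiple, write $n=p^sn'$ with $s\geq1$ and $p\nmid n'$.
Choose $\pi\in\End(A)$ with $\pi\equiv e$ modulo $p^s$ and $\pi\equiv0$ modulo $n'$, and put $\pi'\ceq1-\pi$.
Modulo $n$, the elements $\pi$ and $\pi'$ are orthogonal idempotents.

Define a presheaf of Abelian groups on smooth varieties by
\[
A_\pi\ceq\mathrm{colim}\big(A\xrightarrow{\pi}A\xrightarrow{\pi}\cdots\big),
\]
and define $A_{\pi'}$ likewise.
The first terms of the two systems give homomorphisms $A\to A_\pi$ and $A\to A_{\pi'}$.
By Corollary \ref{cor:congruent}, $M(\pi)$ is an idempotent.
Therefore $M(A_\pi)$, which is the mapping telescope of $M(\pi)$, is the image of this idempotent, and $M(A)\to M(A_\pi)$ is the projection onto it.
\end{thing}

\begin{prop}
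\label{prop:split}
The homomorphism $A\to A_\pi\times A_{\pi'}$ induces an isomorphism
\[
\Sigma^\infty_+A\cong\Sigma^\infty_+A_\pi\wedge\Sigma^\infty_+A_{\pi'}\quad\text{in }\SH_p.
\]
\end{prop}

\begin{proof}
By \eqref{thing:conservative}, it is enough to check this after applying $M$.
The motive of the right side is the image of the idempotent $M(\pi\times\pi')$ on $M(A\times A)$.
The map in question is then $M(u)$, where $u(x)\ceq(\pi x,\pi'x)$.
Put $v(x,y)\ceq\pi x+\pi'y$.
Modulo $n$, we have $vu\equiv\mathrm{id}_A$ and $uv\equiv\pi\times\pi'$.
So $M(v)$ provides an inverse, by Corollary \ref{cor:congruent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
Put $T\ceq\Sigma^\infty_+A_\pi$.
As $A_\pi$ is a presheaf of groups, $T$ is a Hopf algebra in $\SH_p$ whose antipode is an involution.
By Proposition \ref{prop:split} and the zero section of $A_{\pi'}$, the map $\Sigma^\infty_+A\to T$ has a section.
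The proof of that proposition shows that, on motives, this section is the inclusion of the image of $M(\pi)$.

Since $A$ is smooth and projective, $\Sigma^\infty_+A$ is dualizable (\cite[Appendix]{hu}), hence so is $T$.
Idempotents split in $\SH_p$, because it is a triangulated category with countable coproducts.
We may therefore apply \eqref{thing:integrals} in the category of dualizable objects of $\SH_p$.
Let $S_e$ be the object of integrals of $T$.
It is an invertible summand of $T$, and thus of $\Sigma^\infty_+A$.

It remains to find its homology.
The Pontryagin ring $H_*(A,\F_p)$ is the exterior algebra on $H_1(A,\F_p)$, and $\pi$ acts on $H_1(A,\F_p)$ as $e$.
Thus $H_*(M(T))$ is the exterior algebra on $eH_1(A,\F_p)$.
Its subspace $H_*(M(S_e))$ is one-dimensional because $S_e$ is invertible, and by \eqref{eq:integral} it is annihilated by all classes of positive degree.
The only such line is the top exterior power.
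\end{proof}

\section{The Hodge type of an invertible motive}
\label{sec:types}

\begin{thing}
\label{thing:lift}
Let $N$ be an invertible object of $\CHM$.
Write $N=N_0(m)[2m]$, where $N_0$ is the summand of $M(Y)$ cut out by an idempotent $\epsilon$ and $Y$ is smooth and projective.
The space $H_*(N_0)=\epsilon H_*(Y,\F_p)$ is one-dimensional; let $d$ be its degree.

Let $\mathcal A$ be the image of the ring of integral self-correspondences of $Y$ of degree $0$ in
\[
\End(H_*(Y,\Z))\times\End(H_*(Y,\F_p)).
\]
It is a finite $\Z$-algebra, and $\epsilon$ defines an idempotent of $\mathcal A/p$.
Since $R$ is Henselian, this lifts to an idempotent $\tilde\epsilon\in\mathcal A\otimes R$.
Put $W\ceq\tilde\epsilon H_*(Y,R)$.
The universal coefficient sequence is compatible with correspondences, so $\dim(W/p)+\dim(W[p])=1$.
Hence $W$ is free of rank one, lies in degree $d$, and reduces to $H_*(N_0)$.
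Define the line
\[
V\ceq W\otimes_R\Qbar\subseteq H_d(Y,\Q)\otimes\Qbar.
\]

Let $G$ act on the second tensor factor.
For $\sigma\in G$, the line $\sigma V$ is the image of $\sigma(\tilde\epsilon)$, which is a $\Qbar$-linear combination of endomorphisms of Hodge structures.
So $\sigma V$ lies in a single piece of the Hodge decomposition, say the one of bidegree $(-a(\sigma),a(\sigma)-d)$.
We set
\[
\chi_N(\sigma)\ceq a(\sigma)+m.
\]
\end{thing}

\begin{lem}
\label{lem:welldefined}
The function $\chi_N$ depends only on the isomorphism class of $N$, and $\chi_{N\otimes N'}=\chi_N+\chi_{N'}$.
\end{lem}

\begin{proof}
Let $N\to N'$ be an isomorphism, make the choices of \eqref{thing:lift} for both motives, and mark those for $N'$ with primes.
Lift the isomorphism to an integral correspondence $f$ from $Y$ to $Y'$.
Then $\tilde\epsilon'f\colon W\to W'$ is an isomorphism modulo $p$, so $\tilde\epsilon'f$ maps $V$ onto $V'$.
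Consequently, $\sigma(\tilde\epsilon')f$ maps $\sigma V$ onto $\sigma V'$ for every $\sigma\in G$.
This map is a $\Qbar$-linear combination of morphisms of Hodge structures $H_d(Y,\Q)(m)\to H_{d'}(Y',\Q)(m')$, so $a(\sigma)+m=a'(\sigma)+m'$.
Additivity follows from the K\"unneth formula, on using $\tilde\epsilon\otimes\tilde\epsilon'$ as the lift for a tensor product.
\end{proof}

\begin{lem}
\label{lem:serre}
The function $\chi_N$ belongs to $X_p$.
\end{lem}

\begin{proof}
The line $V$ is defined over a number field contained in $\Qbar^D$, so $\chi_N$ is a locally constant function on $G/D$.

Let $\mathbf G$ be the Mumford--Tate group of $H_d(Y,\Q)$, and let $\mu$ be the cocharacter of $\mathbf G_\C$ for which $\mu(z)$ acts as $z^a$ in bidegree $(-a,a-d)$.
Since $\mathbf G$ commutes with $\tilde\epsilon$, it acts on $V$ through a character $\lambda$ defined over $\Qbar$.
It acts on $\sigma V$ through $\sigma\lambda$, and $a(\sigma)=\langle\sigma\lambda,\mu\rangle$.

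Choose a polarization of $H_d(Y,\Q)$.
The group $\mathbf G$ scales it by a character $\nu$ which is defined over $\Q$.
The line $\sigma V$ has a single bidegree, so by positivity it pairs nontrivially with its complex conjugate $c\sigma V$.
Writing characters additively, we obtain $\sigma\lambda+c\sigma\lambda=\nu$.
Now apply $\rho\in G$, which fixes $\nu$, and pair with $\mu$.
This gives $a(\rho\sigma)+a(\rho c\sigma)=\langle\nu,\mu\rangle$, which proves \eqref{eq:serre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:types}]
The two lemmas give the homomorphism, and \ref{item:tate} follows by taking $Y$ to be a point.

\ref{item:formula}.
Apply \eqref{thing:lift} to $M(S_e)$, with $Y=A$ and $m=0$.
By Theorem \ref{thm:spheres}, $d=h$ and $W$ reduces to $\bigwedge^heH_1(A,\F_p)$.
So the endomorphism $\bigwedge^he$ of $H_h(A,R)$ does not kill $W$, and therefore maps $V$ onto the line $\bigwedge^heH_1(A,\Qbar)$.
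Its conjugate $\bigwedge^h\sigma(e)$ preserves Hodge bidegrees and maps $\sigma V$ onto $\bigwedge^h\sigma(e)H_1(A,\Qbar)$.
Thus $a(\sigma)$ is the rank of $\sigma(e)$ on $H_1(A,\C)^{-1,0}\cong\Lie(A)$.

\ref{item:onto}.
Let $\chi\in X_p$, and let $w$ be the constant in \eqref{eq:serre}.
That condition says that $\chi(\rho c')=w-\chi(\rho)$ for every $\rho\in G$ and every conjugate $c'$ of $c$.
Hence $\chi$ is right-invariant under the closed normal subgroup $G'$ generated by the products of two conjugates of $c$.
The image of $c$ in $G/G'$ is central, so every number field fixed by $G'$ is totally real or CM.

The right stabilizer of $\chi$ is open and contains $G'$ and $D$.
Adjoin to its fixed field an imaginary quadratic field in which $p$ splits.
The result is a CM field $E\subset\Qbar^D$, and $\chi$ is a function on $G/\Gal(\Qbar/E)=\Hom(E,\C)$ satisfying $\chi(\phi)+\chi(\bar\phi)=w$.
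Any such function is a $\Z$-linear combination of indicator functions $1_\Phi$ of CM types $\Phi$ of $E$.
Indeed, subtracting $w\cdot1_\Phi$ for one $\Phi$ leaves a combination of the functions $1_{\{\phi\}}-1_{\{\bar\phi\}}$, each of which is a difference of two indicator functions of CM types.
So we may assume that $\chi=1_\Phi$.

Let $A\ceq\C^\Phi/\Phi(\cO_E)$, an Abelian variety with $\cO_E\subseteq\End(A)$.
The inclusion $\cO_E\subset R$ determines a prime of $E$ whose completion is $\Q_p$, hence a direct factor $R$ of the ring $\cO_E\otimes R$.
Let $e$ be the corresponding idempotent.
Then $\sigma(e)$ is the projector onto the eigenspace on which $E$ acts through $\sigma|_E$.
Its rank on $\Lie(A)=\C^\Phi$ is $1_\Phi(\sigma|_E)$.
By \ref{item:formula}, the Hodge type of $M(S_e)$ is $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Let $\omega_K\colon G\to\{\pm1\}$ be the quadratic character of $K$.
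By \ref{thm:types}\ref{item:formula}, the Hodge type of $M(S_K)$ is $(1\pm\omega_K)/2$.
Suppose that a finite product $\bigotimes_KM(S_K)^{\otimes n_K}$ is isomorphic to $\one(b)[a]$.
This product is a Chow motive, so $a=2b$ and $\sum_Kn_K(1\pm\omega_K)/2=b$.
By the linear independence of characters, every $n_K$ is zero.
The statement about the $S_K$ follows by applying $M$.
Finally, $p$ splits in infinitely many imaginary quadratic fields.
\end{proof}

\section{Homotopy groups}
\label{sec:homotopy}

\noindent
Let $\mathbf H$ be the mod-$p$ motivic Eilenberg--Mac Lane spectrum, and write
\[
\mathbf H_{a,b}(Z)\ceq\pi_{a,b}(\mathbf H\wedge Z)=\Hom(\one(b)[a],M(Z)).
\]
The coefficient ring $\mathbf H_{*,*}(S^{0,0})$ is $\F_p[\tau]$, with $\tau$ in bidegree $(0,-1)$.
Fix $K$ as in Corollary \ref{cor:rank}, and let $A$ be the elliptic curve used to define $S_K$.

\begin{lem}
\label{lem:homology}
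The $\F_p[\tau]$-module $\mathbf H_{*,*}(S_K)$ is free on one generator of bidegree $(1,0)$.
\end{lem}

\begin{proof}
By duality, $\mathbf H_{a,b}(\Sigma^\infty_+A)$ is the motivic cohomology group $H^{2-a,1-b}(A,\F_p)$.
It has a realization map to $H_a(A,\F_p)$, which is compatible with correspondences and under which $\tau$ acts invertibly.
For $b\leq0$, this map is bijective.
When $b=0$, this follows from the Kummer sequence.
When $b<0$, it follows from the Beilinson--Lichtenbaum theorem (\cite{voevodsky-bk}), by which motivic cohomology of weight $j$ maps to \'etale cohomology bijectively in degrees $\leq j$ and injectively in degree $j+1$, together with the vanishing of the motivic cohomology of a curve in degrees $>j+1$.
For $b\geq1$, the only nonzero group is $\mathbf H_{2,1}=\F_p$, and it maps isomorphically to $H_2(A,\F_p)$.
Now pass to the summand $M(S_K)$, whose singular homology is a line in degree $1$.
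\end{proof}

\begin{thing}
\label{thing:adams}
Let $\overline{\mathbf H}$ be the fiber of the unit $S^{0,0}\to\mathbf H$.
For a spectrum $Z$, let $Z_s$ be the cofiber of $\overline{\mathbf H}{}^{\wedge s}\wedge Z\to Z$.
Then $Z_1=\mathbf H\wedge Z$, and the fiber of $Z_{s+1}\to Z_s$ is $F_s(Z)\ceq\mathbf H\wedge\overline{\mathbf H}{}^{\wedge s}\wedge Z$.
This tower consists of $p$-complete spectra and depends only on the $p$-completion of $Z$.
We need two facts about it.
\begin{enumerate}
\item\label{item:steenrod}
As an $\mathbf H$-module, $\mathbf H\wedge\mathbf H$ is the direct sum of $\mathbf H$ and of modules $\Sigma^{a,b}\mathbf H$ with $a\geq1$ (\cite{voevodsky-em}).
Hence $F_s(Z)$ is, naturally in $Z$, a direct sum of spectra $\Sigma^{a,b}\mathbf H\wedge Z$ with $a\geq0$.
\item\label{item:converge}
If $Z$ is the $p$-completion of the suspension spectrum of a motivic space, then $Z\to\holim_sZ_s$ induces an isomorphism on $\pi_{*,*}$.
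Indeed, the limit is the $(p,\eta)$-completion, as it is for any connective spectrum (\cite{mantovani}; see \cite{hko} for cellular spectra).
The further completion at $\eta$ does not change $\pi_{*,*}$: for odd $p$ because $2\eta=0$ over $\C$, and for $p=2$ by \cite[Theorem 5.1]{bh}.
By naturality, the same conclusion holds for direct summands of $Z$.
\end{enumerate}
\end{thing}

\begin{proof}[Proof of Theorem \ref{thm:homotopy}]
By Lemma \ref{lem:homology} and \ref{thing:adams}\ref{item:steenrod}, we have $\pi_{0,0}(F_s(S_K))=0$ for all $s$.
So the maps $\pi_{1,0}((S_K)_{s+1})\to\pi_{1,0}((S_K)_s)$ are surjective, and the generator of $\mathbf H_{1,0}(S_K)$ lifts to the homotopy limit.
By \ref{thing:adams}\ref{item:converge}, it is the Hurewicz image of a map $f\colon S^{1,0}\to S_K$.

By Lemma \ref{lem:homology}, $f$ induces an isomorphism on $\mathbf H_{*,*}$.
It therefore induces an isomorphism on the homotopy groups of each layer $F_s$, hence of each stage of the towers, hence of their homotopy limits by the Milnor sequence.
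Applying \ref{thing:adams}\ref{item:converge} to the source and the target of $f$ finishes the proof.
\end{proof}

\end{document}
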